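\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\Mod}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\hA}{\widehat{\mathscr{A}}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ord}{ord}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
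\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Arithmetic volumes of moduli spaces of flat spheres]{Arithmetic volumes of moduli spaces of flat metrics on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volume of a stratum of $d$-differentials in genus $0$ is a self-intersection number of the tautological line bundle, which D.-M.~Nguyen computed by a recursion. The stratum and the bundle are defined over $\Z$, and the area is a Hermitian metric on the bundle. We compute the arithmetic self-intersection number, for any number of singularities and all cone angles. It satisfies a linear recursion whose right hand side is one elementary integral, and we solve this recursion in closed form. Rescaling the metric extracts the ordinary volume, so the result contains the piecewise polynomiality proved by Nguyen and the formula of McMullen. It applies in particular to all Deligne--Mostow weights, arithmetic or not.
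\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Geometric and arithmetic volumes}
For $n\geq3$ let
\[
\Ab_n=\{a\in\R_{>0}^n:\ a_1+\dots+a_n=n-2\},\qquad \mu_i=1-a_i,\qquad N=n-3,\qquad s=n-2 .
\]
Represent a point of $\Mod_{0,n}$ by $(x_1,\dots,x_n)$ with $x_n=\infty$. The multivalued form
\[
\sigma=\prod_{i<n}(u-x_i)^{-\mu_i}\,du
\]
defines a flat metric on the sphere with cone angle $2\pi a_i$ at $x_i$. We write $A$ for its area divided by $\pi$, and put
\[
\omega=-\frac{i}{2\pi}\,\partial\bar\partial\log A,\qquad \sA(a)=\int_{\Mod_{0,n}}\omega^{N}.
\]
When no $a_i$ is an integer, $(-1)^{N}\pi^{s}\sA(a)/s!$ is the volume of the moduli space of these metrics, as defined by Thurston \cite{Th} and Veech \cite{Ve}.

For angles less than $2\pi$ the volume was computed by McMullen \cite{McM} and by Koziarz--Nguyen \cite{KN}. If $a\in\frac1d\Z^n$, then $\sigma^d$ is a $d$-differential. In this case $\sA(a)=L^N$, where $L^{\otimes d}$ is the tautological bundle on the incidence variety compactification of the stratum \cite{CMZ,Ng}. The main theorem of Nguyen \cite[Th.~5.1]{Ng} is a quadratic recursion for $L^N$. From it he deduces that $\sA$ is a continuous piecewise polynomial function with rational coefficients \cite[Th.~1.2]{Ng}. Sauvaget \cite{Sau} found a different recursion, valid in every genus. See \cite{CM} for a recent survey.

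The compactification and the $\Q$-line bundle $L$ are defined over $\Z$ (see \S\ref{sec:model}). For $\tau\in\R$, let $\ol L$ be $L$ with the metric $\|\sigma\|^2=e^{-\tau}A$. Its \emph{arithmetic volume} is
\[
\hA_\tau(a)=2\,\widehat{\deg}\big(\hat c_1(\ol L)^{N+1}\big),
\]
normalized so that $\hA_\tau=-\log\|\sigma\|^2$ for $n=3$ and $(x_1,x_2)=(0,1)$. This number refines the geometric volume, because
\begin{equation}\label{eq:scaling}
\hA_\tau(a)=\hA_0(a)+(n-2)\,\tau\,\sA(a).
\end{equation}
The purpose of this paper is to lift Nguyen's two theorems from $\sA$ to $\hA_\tau$.

Arithmetic volumes are known for several families of Shimura varieties. We mention the work of Bost and K\"uhn on modular curves \cite{Ku}, of Yuan on Shimura curves \cite{Yu}, and of Bruinier--Howard \cite{BH} and Guo \cite{Gu} on unitary Shimura varieties. The answers are logarithmic derivatives of $L$-functions, as conjectured by Maillot--R\"ossler \cite{MR}. Andreasson--Berman \cite{AB} computed the height of $\Pb^1_\Z$ with a constant curvature metric having three cone points, which is the geometry of our case $n=4$. For $n\geq5$ and general angles the moduli space is not a Shimura variety, and $\omega$ is in general indefinite. We know of no earlier formula in this situation.

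\subsection{Statements of the main results}
Let $H_k=1+\frac12+\dots+\frac1k$, with $H_0=0$, and let $\hh_s=H_1+\dots+H_{s-1}$. As in \cite{BGS}, it is convenient to normalize the arithmetic volume by setting
\[
\sH_\tau(a)=\hA_\tau(a)+\hh_{n-2}\,\sA(a).
\]
For a nonempty $B\subset\{1,\dots,n\}$ let
\[
a_B=1-\sum_{i\in B}\mu_i,\qquad E_B=(a_B)_{|B|-1},\qquad\text{where } (x)_k=x(x+1)\cdots(x+k-1).
\]
If $a_B>0$, then $2\pi a_B$ is the angle created by the collision of the points of $B$. Let $\Pc(a)$ be the set of partitions $\Sc$ of $\{1,\dots,n\}$ such that $a_B>0$ for every block $B$. For $\Sc\in\Pc(a)$ put $a_\Sc=(a_B)_{B\in\Sc}\in\Ab_{|\Sc|}$ and $E_\Sc=\prod_{B\in\Sc}E_B$. Finally let
\[
\Zc(a)=\int_0^\infty\left(\frac{\prod_{i=1}^n(1-e^{-a_it})}{(1-e^{-t})^{n-2}}-1+e^{-t}\right)\frac{dt}{t}.
\]

\begin{Theorem}\label{th:main}
The function $\sH_\tau$ extends continuously from the rational points to $\Ab_n$. For all $n\geq3$, $a\in\Ab_n$ and $\tau\in\R$,
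\begin{equation}\label{eq:main}
\sum_{\Sc\in\Pc(a)}E_\Sc\,\sH_\tau(a_\Sc)=(n-3)!\,\big(\tau+\Zc(a)\big).
\end{equation}
\end{Theorem}

The partition into singletons contributes $\sH_\tau(a)$, and every other term has fewer points. So \eqref{eq:main} is a recursion. It has no hypothesis on the angles. Multiples of $2\pi$ are allowed, and so are the angles with some $a_B=0$. For the latter the metric has logarithmic singularities, and $\hA_\tau$ is taken in the sense of \cite{BKK}.

To state the solution we need one more definition. A \emph{nested family} on a set $K$ is a set $\Nc\ni K$ of subsets of $K$ with at least two elements, any two of which are disjoint or comparable. The \emph{children} of $B\in\Nc$ are its maximal proper subsets that are singletons or belong to $\Nc$. Let $k_B$ be their number. Put $G_K=1$ if $|K|=1$, and otherwise
\[
G_K=\sum_{\Nc}(-1)^{|\Nc|-1}\prod_{B\in\Nc}(-a_B)^{k_B-1},
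\]
where $\Nc$ runs over the nested families on $K$ with $a_B<0$ for all $B\in\Nc\setminus\{K\}$.

\begin{Theorem}\label{th:closed}
For all $a\in\Ab_n$,
\begin{equation}\label{eq:closed}
\sH_\tau(a)=\sum_{\Sc\in\Pc(a)}(|\Sc|-3)!\,\big(\tau+\Zc(a_\Sc)\big)\prod_{K\in\Sc}G_K .
\end{equation}
If all $a_i\leq1$, then $G_K=(-a_K)^{|K|-1}$ in this formula.
\end{Theorem}

We call $a$ \emph{generic} if $a_B\neq0$ for all $B$. The connected components of the set of generic vectors are called \emph{chambers}. Let $Q_k(x)=(1-x)(2-x)\cdots(k-x)$, and let $\zeta'(z,x)$ be the $z$-derivative of the Hurwitz zeta function.

\begin{Corollary}\label{cor:main}\hfill
\begin{itemize}
\item[(a)] For all $a\in\Ab_n$ and all $i$,
\begin{equation}\label{eq:geometric}
\sum_{\Sc\in\Pc(a)}(|\Sc|-2)\,E_\Sc\,\sA(a_\Sc)=(n-3)!,\qquad
\sum_{\Sc\in\Pc(a),\ \{i\}\in\Sc}E_\Sc\,\sA(a_\Sc)=Q_{n-3}(a_i).
\end{equation}
On each chamber, $\sA$ is a polynomial of degree at most $n-3$ with integer coefficients.
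\item[(b)] On each chamber, $\sH_0$ is a finite linear combination over $\Q[a]$ of functions $\zeta'(-k,a_B+j)$, with $0\leq k\leq n-3$ and $j\in\Z$. For a stratum of $d$-differentials, $\hA_0$ is therefore a rational combination of $1$, logarithms of primes, and the numbers $\zeta'(-k,j/d)$ with $1\leq j\leq d$.
\end{itemize}
\end{Corollary}

\begin{Remark}\hfill
\begin{itemize}
\item[$\bullet$] Part (a) computes the same numbers as \cite[Th.~5.1]{Ng} and recovers \cite[Th.~1.2]{Ng}. For angles less than $2\pi$, the coefficient of $\tau$ in \eqref{eq:closed} is McMullen's formula. Since $(n-3)!=|\chi(\Mod_{0,n})|$, the first identity in \eqref{eq:geometric} is of Gauss--Bonnet type, like those of \cite{McM,CMS}.
\item[$\bullet$] Together with Proposition~\ref{prop:induction}, the theorems give the integrals of $\log A$, and of the logarithm of the modulus of any cross-ratio, against Thurston's volume form.
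\item[$\bullet$] The proof differentiates in the angles, as in Schl\"afli's formula and in the computation of the three-point Liouville action in \cite{ZZ}. The description of the boundary divisors as projective bundles follows \cite[\S4]{Ng}. We obtain the derivative by adding a cone point whose angle tends to $2\pi$.
\item[$\bullet$] We treat only genus $0$. When the moduli space is a Shimura variety, we do not compare our integral model with the canonical one.
\end{itemize}
\end{Remark}

\subsection{Organization}
In \S\ref{sec:form} we compute the density of $\omega^N$. In \S\ref{sec:model} we define the arithmetic volume and prove that it is continuous. The heights of the boundary divisors are computed in \S\ref{sec:boundary}. They lead in \S\ref{sec:variation} to a differential equation, which is integrated in \S\ref{sec:proof}. Appendix~\ref{sec:examples} contains examples. From now on $\tau$ is usually omitted from the notation.

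\section{The volume form}\label{sec:form}

Let $l(x)=\Gamma(x)/\Gamma(1-x)$. It satisfies $l(x)l(1-x)=1$ and $l(1+x)=-x^2l(x)$, and it vanishes at the positive integers. The next formula is a version of Veech's integral formula \cite{Ve}. We include a proof because we need the constant.

\begin{Proposition}\label{prop:density}
Normalize $(x_1,x_2,x_n)=(0,1,\infty)$, and let $dx$ be Lebesgue measure in the other points. Then
\begin{equation}\label{eq:density}
\omega^N=\frac{N!}{\pi^N}\prod_{i=1}^nl(a_i)\prod_{i<j<n}|x_i-x_j|^{-2(\mu_i+\mu_j)}\,A^{-s}\,dx .
\end{equation}
In particular $A=l(a_1)l(a_2)l(a_3)$ for $n=3$.
\end{Proposition}

\begin{proof}
We use the following integral \cite{BF}, valid for $\beta_j>0$ with $\beta_1+\dots+\beta_{s+1}<1$:
\[
\frac1{s!\,\pi^s}\int_{\C^s}\prod_{k<k'}|u_k-u_{k'}|^2\prod_{k,j}|u_k-x_j|^{2\beta_j-2}\prod_k d^2u_k
=\frac{\prod_jl(\beta_j)}{l(\sum_j\beta_j)}\prod_{i<j}|x_i-x_j|^{2\beta_i+2\beta_j-2}.
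\]
Let $x_2$ vary too, and let $\Delta$ be the determinant of $(\partial_j\bar\partial_kA)_{2\leq j,k<n}$. The function $A$ and its $x$-derivatives continue meromorphically in $\mu$. Consider the region where $\mu_1<1$, $\mu_n<2$ and the other $\mu_j$ are negative. There the matrix is $1/\pi$ times the Gram matrix of the square integrable forms $\mu_j\sigma/(u-x_j)$.

By the identities of Andr\'eief and Cauchy, $\Delta$ is then $\prod_{1<j<n}\mu_j^2\prod_{1<j<k<n}|x_j-x_k|^2$ times the integral above, with $\beta_1=a_1$ and $\beta_j=-\mu_j$ for $j>1$. We have $\sum\beta_j=-a_n$, $\mu_j^2\,l(-\mu_j)=-l(a_j)$ and $1/l(-a_n)=-a_n^2\,l(a_n)$. Hence, for all $\mu$,
\[
\Delta=(-1)^Na_n^2\prod_il(a_i)\prod_{i<j<n}|x_i-x_j|^{-2(\mu_i+\mu_j)}.
\]
Since $A(tx)=|t|^{-2a_n}A(x)$, at $x_2=1$ we also have $\Delta=a_n^2A^{s}\det(\partial_j\bar\partial_k\log A)_{3\leq j,k<n}$. Comparing the two expressions gives \eqref{eq:density}.
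\end{proof}

\section{The integral model and the arithmetic volume}\label{sec:model}

\subsection{The area near the boundary}
Keep $x_n=\infty$. The components of a stable curve in $\ol\Mod_{0,n}$ are indexed by a nested family $\Nc$ on $K_0=\{1,\dots,n-1\}$. For $K\in\Nc$ choose $i,j\in K$ in different children, and put $x_K=x_i$ and $r_K=x_j-x_i$. Normalize $x_{K_0}=0$ and $r_{K_0}=1$. For $K\neq K_0$ let $K^+$ be the parent of $K$ and let $t_K=r_K/r_{K^+}$. The $t_K$ are local equations of the boundary divisors over $\Z$. With coordinates $y$ on the boundary stratum they form a chart. Put
\[
m_K=\prod_{K'\in\Nc,\ K\subseteq K'\subsetneq K_0}t_{K'}^{a_{K'}},\qquad \ell_K=-\log|t_K|^2,\qquad \ell=3+\sum_K\ell_K .
\]
On a small polydisc we use the Poincar\'e metric $\sum\ell_K^{-2}|dt_K/t_K|^2+|dy|^2$ and the conic metrics $\sum|t_K|^{2\eps}|dt_K/t_K|^2+|dy|^2$, where $\eps>0$. All constants below are locally uniform in $a$.

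\begin{Lemma}\label{lm:area}
We have $A=\sum_{K\in\Nc}|m_K|^2\alpha_K$, where $C^{-1}\leq\alpha_K\leq C\ell$, and the forms $\partial\alpha_K/\alpha_K$ and $\partial\bar\partial\alpha_K/\alpha_K$ are bounded in the Poincar\'e metric.

Suppose that $a$ is generic. Then the $\alpha_K$ are continuous on the polydisc, and these forms are bounded in a conic metric. If moreover $m_{K'}/m_K\to0$ for all neighbours $K'$ of $K$, then $\pi\alpha_K|_{t=0}$ is the area of the limit of $\sigma/m_K$ on the component $K$.
\end{Lemma}

\begin{proof}
Use a smooth partition of unity to cut the sphere into one neck for each node and one core for each component. In the coordinate $(u-x_K)/r_K$, the core of $K$ contributes $|m_K|^2$ times a positive function that is smooth on the whole polydisc. Indeed, the only singularities of the integrand are at marked points, and a local translation keeps them fixed.

On the neck between $K$ and $K^+$ use the coordinates $(u-x_K)/r_{K^+}$ and $r_K/(u-x_K)$, whose product is $t=t_K$. If $a_K\geq0$, call them $w,w'$ in this order and assign the neck to $K^+$. Otherwise call them $w',w$ and assign the neck to $K$. The neck then adds to the corresponding $\alpha$ a term
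\[
\nu=\int|w|^{2b}F(w,t/w)\,\frac{d^2w}{|w|^2},\qquad b=|a_K| .
\]
Here $F\geq0$ is smooth in $w,w'$ and in the remaining coordinates, has compact support in $(w,w')$, and is positive at $w=w'=0$. Thus $C^{-1}\max(1,\ell_K|t|^{b/2})\leq\nu\leq C\ell_K$.

Splitting the integral at $|w|=|t|^{1/2}$, we find
\[
t\partial_t\nu=\int|w|^{2b}\,w'F_{w'}\,\frac{d^2w}{|w|^2}=O(|t|^b+|t|^{1/2}).
\]
One integration by parts gives
\[
|t|^2\partial_t\partial_{\bar t}\nu=b\,t\partial_t\nu+\int|w|^{2b}\,\bar ww'F_{\bar ww'}\,\frac{d^2w}{|w|^2}=O(b|t|^b+|t|^{1/2}).
\]
These are $O(\nu/\ell_K)$ and $O(\nu/\ell_K^2)$. Derivatives in the remaining coordinates only change $F$, so they obey the same upper bounds. If $b$ is bounded below, then both expressions are bounded by a positive power of $|t|$, and $\nu$ is continuous at $t=0$. In the situation of the last assertion, all the necks adjacent to $K$ are assigned to $K$, and the assertion follows.
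\end{proof}

Let $f_K=\log(|m_K|^2\alpha_K)$ and $p_K=e^{f_K}/A$. Then
\begin{equation}\label{eq:logsum}
\partial\bar\partial\log A=\sum_Kp_K\,\partial\bar\partial\log\alpha_K+\sum_{\{K,K'\}}p_Kp_{K'}\,\partial(f_K-f_{K'})\wedge\bar\partial(f_K-f_{K'}).
\end{equation}
For $\lambda=\log|m_K/m_{K'}|^2$ we have $p_Kp_{K'}\leq\min(1,C\ell e^{-|\lambda|})$. Hence
\begin{equation}\label{eq:Omega}
\pm\,\omega\leq C(\log\ell)^2\,\Omega,\qquad \Omega=\sum_\lambda\frac{i\,\partial\lambda\wedge\bar\partial\lambda}{1+\lambda^2}+i\,\partial\bar\partial|y|^2 .
\end{equation}
Here $\lambda$ runs over the $\ell_K$ and the $\log|m_K/m_{K'}|^2$. All of them are linear forms in the $\ell_K$.

We need a second estimate. Put $s_K=k_K-1\geq1$, so that $\sum_Ks_K=s$. The measure $\prod|x_i-x_j|^{-2(\mu_i+\mu_j)}dx$ is comparable to $\prod|m_K|^{2s_K}\prod|t_K|^{-2}d^2t_K\,dy$. For generic $a$, formula \eqref{eq:density} therefore gives an $\eps>0$ such that
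\begin{equation}\label{eq:decay}
|\omega^N|\leq C\prod_i|l(a_i)|\ \prod_{K\neq K_0}|t_K|^{\eps-2}d^2t_K\,dy .
\end{equation}
The function $\log A$, its derivatives in $a$, and the logarithms of the moduli of cross-ratios grow at most polynomially in $\ell$. So inside a chamber we may take limits and differentiate under their integrals against $\omega^N/\prod l(a_i)$.

\subsection{Definition of the arithmetic volume}
Let $a\in\frac1d\Z^n$. Blow up boundary strata of $\ol\Mod_{0,n}$ over $\Z$ repeatedly until, locally, one of the monomials $m_K^d$ divides all the others. We obtain a scheme $\Xc$, smooth and projective over $\Z$. Let $L$ be the $\Q$-line bundle on $\Xc$ generated locally by $\sigma/m_K$ for this $K$. The $d$-differential $(\sigma/m_K)^d$ extends to the stable fibres and vanishes identically on none of them, in any characteristic. Thus $L^{\otimes d}$ is the pullback of the tautological bundle of the incidence variety compactification over $\Z$. The divisor of $\sigma$ is supported on the boundary, and further blowups do not change intersection numbers.

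A continuous metric is \emph{integrable} if it is a quotient of continuous semipositive metrics on ample bundles. Such metrics have arithmetic intersection numbers, which satisfy the projection formula \cite{Zh,Ma}. We double all these numbers, as in the introduction. For a rational section $\sigma$, the induction formula \cite{BGS,CT} reads
\begin{equation}\label{eq:BGS}
\ol L^{N+1}=\sum_D\ord_D(\sigma)\,(\ol L|_D)^N-\int\log\|\sigma\|^2\,c_1(\ol L)^N .
\end{equation}
It also holds for mixed products, and the measure does not charge divisors.

If $a$ is generic, the area metric is continuous on $\Xc(\C)$. By Lemma~\ref{lm:area} and \eqref{eq:logsum}, its curvature is bounded by a conic metric on $\Xc(\C)$. A conic metric is dominated by a K\"ahler current with continuous local potentials, so the area metric is integrable.

To treat all $a$ we introduce a reference metric. For an ordered triple $T$ of marked points, let $u_T$ be the coordinate sending them to $0,1,\infty$, and let $u_{T,j}=u_T(x_j)$. Write $\sigma=c_T\prod_j(u_T-u_{T,j})^{-\mu_j}du_T$, with the product over the finite $u_{T,j}$, and set
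\[
\|\sigma\|_0^2=\sum_T|c_T|^2\prod_{j\notin T}(1+|u_{T,j}|^2)^{-\mu_j}.
\]
In a chart, the term $T$ is $|m_K|^2$ times a smooth positive function, where $K$ is the component that separates the points of $T$. So $\ol L_0=(L,\|\cdot\|_0)$ is always integrable, and its curvature $\omega_0$ satisfies \eqref{eq:Omega}. The function $g=\log(\|\cdot\|_0^2/\|\cdot\|^2)$ is $O(\log\ell)$. We define
\begin{equation}\label{eq:def}
\hA(a)=\ol L_0^{N+1}+\int_{\Mod_{0,n}}g\sum_{j=0}^N\omega^j\wedge\omega_0^{N-j}.
\end{equation}
For generic $a$ this equals $\ol L^{N+1}$, by the formula for a change of metric. In general, the estimates above show that $g$ and its derivatives $\partial g$, $\bar\partial g$, $\partial\bar\partial g$ have log-log growth on $\Xc(\C)$, and \eqref{eq:def} is the intersection number of \cite{BKK}. Only \eqref{eq:def} is used below.

\begin{Proposition}\label{prop:continuous}
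The function $\sA$ is continuous on $\Ab_n$, and $\hA$ extends continuously to $\Ab_n$.
\end{Proposition}

\begin{proof}
We may assume $n\geq4$. The integrands in \eqref{eq:def} and in the definition of $\sA$ make sense for real $a$ and are continuous in $(a,x)$. In a chart with $k$ nodes they are bounded by $C(\log\ell)^C\Omega^N$. Up to constants, $\Omega^N$ is a sum of terms
\[
\delta^2\prod_{j=1}^k(1+\lambda_j^2)^{-1}\ \prod_Kd\ell_K\,d\arg t_K\ dy,
\]
where $\delta$ is the determinant of the linear forms $\lambda_1,\dots,\lambda_k$. If $\delta\neq0$, take the $\lambda_j$ as variables. The contribution of the region $\ell\geq R$ is then at most
\[
C|\delta|\int_{|\lambda|\geq|\delta|R/C}\log^C\Big(3+\frac{C|\lambda|}{|\delta|}\Big)\prod_j\frac{d\lambda_j}{1+\lambda_j^2}.
\]
As $R\to\infty$ this tends to $0$, uniformly for bounded $\delta$. So both integrals converge and are continuous in $a$.

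It remains to treat $\ol L_0^{N+1}$. Normalize $\sigma$ as in Proposition~\ref{prop:density}, and let $\ol D_a$ be its arithmetic divisor for $\|\cdot\|_0$. Let $\ol G$ be the sum of the polar divisors of all the cross-ratios $u_{T,j}$, with Green function $\sum\log(1+|u_{T,j}|^2)$. It is nef and effective.

Each $|c_T|$ is a monomial in the $|u_{T,j}|$ whose exponents are affine in $a$. It follows that $\pm\ol D_a\leq C\ol G$ and $\pm(\ol D_a-\ol D_{a'})\leq C|a-a'|\,\ol G$ on a common model. For large $C$ the divisor $C\ol G-\ol D_a$ is nef: its metric is semipositive, and a multiple of it is generated by monomials in cross-ratios that have norm at most $1$. An effective divisor has nonnegative product with $N$ nef ones. Expanding in nef classes, we get $|\ol D_a^{N+1}-\ol D_{a'}^{N+1}|\leq C|a-a'|$.
\end{proof}

In particular \eqref{eq:scaling}, which is clear for generic rational $a$, holds on all of $\Ab_n$.

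\section{Heights of the boundary divisors}\label{sec:boundary}

In this section and the next, $a$ is generic. For $I\subsetneq\{1,\dots,n\}$ put $b_I=-a_I$ and $s_I=|I|-1$. If $b_I>0$, then $a[I]=((a_i)_{i\in I},b_I)$ is a generic point of $\Ab_{|I|+1}$. For any function $F$ of the angles we write $F_I=F(a[I])$. Let $D_I=D_{I^c}$ be the boundary divisor of $\ol\Mod_{0,n}$ that separates $I$ from its complement. We define \emph{principal degenerations} $\Gamma$ of two types. Each comes with a monomial valuation $\ord_\Gamma$ and two numbers.
\begin{itemize}
\item[$\bullet$] \emph{Type 1.} $\Gamma=\{I\}$ with $|I|=n-2$ and $b_I>0$. Then $\ord_\Gamma$ is the order along $D_I$, and $\sA_\Gamma=\sA_I$, $\sH_\Gamma=\sH_I$.
\item[$\bullet$] \emph{Type 2.} $\Gamma=\{I,J\}$ with $I\cap J=\varnothing$, $|I|+|J|=n-1$ and $b_I,b_J>0$. Then $\ord_\Gamma$ takes the value $b_J$ on $D_I$ and the value $b_I$ on $D_J$, and
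\[
\sA_\Gamma=-\sA_I\sA_J,\qquad \sH_\Gamma=-\sH_I\sA_J-\sA_I\sH_J .
\]
\end{itemize}
We write $\ord_\Gamma(\sigma)$ for the order of $\sigma$ as a section of $L$. In the normalization of a chart it equals $\min_K\ord_\Gamma(m_K)$, which makes sense for real $a$. If $U=\sum c_j\log|u_j|^2$ with $u_j$ cross-ratios and $c_j\in\R$, we put $\ord_\Gamma U=\sum c_j\ord_\Gamma u_j$.

\begin{Proposition}\label{prop:induction}
Normalize $\sigma$ as in Proposition~\ref{prop:density}. For generic $a$,
\begin{align}
\sA&=\sum_\Gamma\ord_\Gamma(\sigma)\,\sA_\Gamma\qquad(n\geq4),\label{eq:A}\\
\sH&=\sum_\Gamma\ord_\Gamma(\sigma)\,\sH_\Gamma-\int\log\|\sigma\|^2\,\omega^N+H_N\,\sA,\label{eq:H}\\
\int U\,\omega^N&=\sum_\Gamma\ord_\Gamma(U)\,\sH_\Gamma .\label{eq:U}
\end{align}
In particular $\sA$ and $\sH$ are smooth on each chamber.
\end{Proposition}

Up to the choice of the section, \eqref{eq:A} is the recursion of \cite{Ng} for generic angles. Formula \eqref{eq:H} is not yet a recursion, because the integral is unknown.

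\begin{proof}
The case $n=3$ is the definition. By \eqref{eq:decay} and Proposition~\ref{prop:continuous}, we may assume $a\in\frac1d\Z^n$.

Let $D$ be a boundary divisor of $\Xc$. Its interior is a torus bundle over a stratum of $\ol\Mod_{0,n}$, with nested family $\Nc$. Let $K_1,\dots,K_r$ be the members of $\Nc$ for which $\ord_Dm_K$ is smallest, and call them the top components. By Lemma~\ref{lm:area}, the area on $L|_D$ is the sum of the areas of the top components. Let $(\Xc_j,L_j)$ be the model for the angles of the component $K_j$, and let
\[
P=\Pb(L_1^{\otimes d}\oplus\dots\oplus L_r^{\otimes d})\longrightarrow\Xc_1\times\dots\times\Xc_r
\]
be the bundle of lines. Let $\ol L_P$ be $\frac1d\mathcal O(-1)$, with the metric given by the total area. The map $D\dashrightarrow P$ that remembers the top components is given by forgetful maps and monomials in cross-ratios. After further blowups of strata it is a morphism over $\Z$, and it pulls $\ol L_P$ back to $\ol L|_D$.

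The relative dimensions of $P$ and $D$ are $\sum_j(k_{K_j}-1)-1$ and $s-2$. If the first is smaller, the degree and the height of $D$ vanish by the projection formula. Since $a$ is generic, two top components are never adjacent. So the only remaining case is that exactly one component is not a top component, and it has three special points. These cannot all be nodes, since three disjoint sets cannot each have $\sum\mu_i>1$. Thus $D$ comes from a principal degeneration $\Gamma$.

In type 1, $D\to P=\Xc_I$ is birational. The degree of $D$ is $\sA_\Gamma$ and its height is $\sH_\Gamma-\hh_{s-1}\sA_\Gamma$.

In type 2, let $t_I,t_J$ be equations of $D_I,D_J$. The ratio of the two top monomials is $t_I^{b_I}/t_J^{b_J}$. Hence $(\ord_Dt_I,\ord_Dt_J)$ is the primitive integer vector $\kappa\,(b_J,b_I)$, for some $\kappa>0$. So $\ord_D=\kappa\ord_\Gamma$, and $D\to P$ has degree $d/\kappa$.

We now compute the height of $P$, as for the join in \cite{BGS}. Let $\xi,\xi_I,\xi_J$ be the duals of $\ol L_P,\ol L_I,\ol L_J$, and let $p$ be the fraction of the area carried by $I$. The class $\xi-\xi_I$ is $\frac1d$ times the section $\{p=0\}$, with Green function $-\log p$. On that section $\xi=\xi_J$. Also
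\[
c_1(\xi)=p\,c_1(\xi_I)+(1-p)\,c_1(\xi_J)+\tfrac1d\,dp\wedge\vartheta,
\]
where $\vartheta$ is an angular form of integral $1$ on the circles in the fibres. Put $m=s_I+s_J=s-1$. Then $\xi_I^m=0$, so $\xi^m=(\xi-\xi_I)\sum_j\xi^j\xi_I^{m-1-j}$. The induction formula gives
\[
d\cdot\xi^m=\xi_I^{s_I}\deg\xi_J+\xi_J^{s_J}\deg\xi_I+\eta\,\deg\xi_I\deg\xi_J,\qquad d\cdot\deg\xi=\deg\xi_I\deg\xi_J .
\]
The right hand sides are computed on $\Xc_I$ and $\Xc_J$, and the fibre integral $\eta$ depends only on $s_I$ and $s_J$. To find it, apply the same formula with $d=1$ to $\Pb^{s_I-1}$ and $\Pb^{s_J-1}$. The doubled Fubini--Study height of $\Pb^{k-1}$ is $\hh_k$ \cite{BGS}, so $\eta=\hh_m-\hh_{s_I}-\hh_{s_J}$. Passing to duals, we find that $D$ has degree $\sA_\Gamma/\kappa$ and height $(\sH_\Gamma-\hh_{s-1}\sA_\Gamma)/\kappa$.

This proves \eqref{eq:A}. Formula \eqref{eq:H} follows from \eqref{eq:BGS}, because $\hh_s-\hh_{s-1}=H_N$. The same argument applies to $\sigma$ multiplied by a cross-ratio, and subtracting gives \eqref{eq:U}. Smoothness follows from \eqref{eq:decay} and \eqref{eq:H} by induction on $n$.
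\end{proof}

\section{Variation of the angles}\label{sec:variation}

\subsection{Adding an almost regular point}
Add a point $x_0$ with angle parameter $1-\eps$. More precisely, let $a^\eps=(1-\eps,a')\in\Ab_{n+1}$, where $\eps\to0^+$ and $a'\to a$. The limit $(1,a)$ is generic. Since $l(1-\eps)\sim\eps$, formula \eqref{eq:density} gives
\begin{equation}\label{eq:limit}
\eps^{-1}\omega_{a^\eps}^{N+1}\longrightarrow s\,\omega^N\otimes\rho,
\end{equation}
where $\rho$ is the flat area measure in $x_0$, normalized to have mass $1$. The convergence is dominated, by \eqref{eq:decay}.

For small $\eps$, the principal degenerations of $a^\eps$ are of two kinds.
\begin{itemize}
\item[(i)] The point $x_0$ collides with a point $x_i$. Then $\sH_\Gamma=\sH(a'-\eps e_i)$, where $e_i$ is the $i$-th basis vector.
\item[(ii)] The index $0$ is added to one of the sets of a principal degeneration of $a$.
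\end{itemize}
There are no others. The point left over in type 2 has angle parameter $1+b_I+b_J>1$, so it is not $x_0$. The set $\{0,i\}$ cannot occur, because $b_{\{0,i\}}<0$.

\begin{Lemma}\label{lm:regular}
We have $\eps^{-1}\sA(a^\eps)\to s\sA(a)$ and $\eps^{-1}\sH(a^\eps)\to(s+1)\sH(a)+s\sA(a)$. In particular $\sA(1,a)=\sH(1,a)=0$.
\end{Lemma}

\begin{proof}
The first limit follows from \eqref{eq:limit}. We prove the second by induction on $n$. For degenerations of kind (ii), the induction hypothesis gives
\begin{equation}\label{eq:lifts}
\begin{aligned}
\eps^{-1}\sH_{\{I\cup0\}}&\to s\,\sH_I+s_I\sA_I,\\
\eps^{-1}\sH_{\{I\cup0,J\}}&\to-(s_I+1)\sH_I\sA_J-s_I\sA_I\sH_J-s_I\sA_I\sA_J .
\end{aligned}
\end{equation}
For either type, the sum of these limits over the degenerations lying above a given $\Gamma$ is $s\sH_\Gamma+(s-1)\sA_\Gamma$. The corresponding orders of $\sigma$ tend to $\ord_\Gamma(\sigma)$. In kind (i) the order of $\sigma$ is $0$ for $i<n$, and it is $\eps$ for $i=n$.

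Divide \eqref{eq:H} for $a^\eps$ by $\eps$, and use \eqref{eq:A} and \eqref{eq:H} for $a$. The limit is
\[
\sH+s(\sH-H_{s-1}\sA)+(s-1)\sA+sH_s\sA=(s+1)\sH+s\sA .
\]
For $n=3$ there is no degeneration of kind (ii) and $s=1$, so the same computation starts the induction.
\end{proof}

\subsection{The differential equation}
Let $|I|\leq n-2$ and $b_I>0$. Put $C_I=1$ if $|I|=n-2$. Otherwise put $C_I=-\sum_Jb_J\sA_J$, where $J$ runs over the sets such that $\{I,J\}$ is of type 2. For a symmetric function $F$ of the angles, given for every number of points, define
\[
\nabla F=dF+\sum_IC_I\,F_I\,db_I .
\]
Let $\sX=(n-2)\sA$ and $\varphi=\log|l|$. Then $\varphi'(x)=\psi(x)+\psi(1-x)$, where $\psi=\Gamma'/\Gamma$.

\begin{Proposition}\label{prop:ode}
At generic $a$ without integer entries,
\[
\nabla\sX=0,\qquad \nabla\sH=2\,d\sA-\sA\sum_i\varphi'(a_i)\,da_i .
\]
\end{Proposition}

\begin{proof}
Fix $v\in\R^n$ with $\sum v_i=0$, and denote the derivative along $v$ by a dot. The function
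\[
U=\sum_{1\leq i<j\leq n}(v_i+v_j)\log|x_i-x_j|^2-s\sum_{i=1}^nv_i\log|x_0-x_i|^2
\]
has total weight zero at each point. It is therefore a combination of logarithms of cross-ratios on $\Mod_{0,n+1}$, and when $x_n=\infty$ the terms containing $x_n$ are omitted. We have $\dot A/A=\int\sum_{i<n}v_i\log|x_0-x_i|^2\,d\rho$. Differentiating \eqref{eq:density}, and using \eqref{eq:limit} and \eqref{eq:U}, we get
\begin{equation}\label{eq:derivative}
s\Big(\dot\sA-\sA\sum_iv_i\varphi'(a_i)\Big)=s\int U\,\omega^N\otimes\rho=\lim_{\eps\to0}\frac1\eps\sum_\Gamma\ord_\Gamma(U)\,\sH_\Gamma .
\end{equation}
The last sum is over the principal degenerations of $a^\eps$, with $a'=a+\eps e_1$.

For $K\subset\{1,\dots,n\}$, the order of $U$ along the divisor where the points of $K$ collide is $(|K|-1)\sum_{i\in K}v_i$. So the degenerations of kind (i) contribute
\[
\lim\ -\frac s\eps\sum_iv_i\,\sH(a'-\eps e_i)=s\,\dot\sH .
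\]
For $\{I\cup0\}$ the order is $\dot b_I$. By \eqref{eq:lifts} the contribution is $(s\sH_I+\sX_I)\dot b_I$.

For $\{I\cup0,J\}$ the order is $(s_J+1)b_J\dot b_I-s_Jb_I\dot b_J$. Multiply it by the limit in \eqref{eq:lifts}, and add the same expression with $I$ and $J$ exchanged. Since $s_I+s_J+1=s$, the result is
\[
-b_J\sA_J\,(s\sH_I+\sX_I)\,\dot b_I-b_I\sA_I\,(s\sH_J+\sX_J)\,\dot b_J .
\]
Thus \eqref{eq:derivative} says that
\[
s\Big(d\sA-\sA\sum_i\varphi'(a_i)\,da_i\Big)=s\,\nabla\sH_\tau+\nabla\sX-s\,d\sA .
\]
This holds for every $\tau$, and $\sH_\tau=\sH_0+\tau\sX$. The coefficient of $\tau$ gives $\nabla\sX=0$, and the second equation follows.
\end{proof}

\section{The recursive formula and its solution}\label{sec:proof}

\subsection{A polynomial identity}
We write $\Sc\vdash K$ when $\Sc$ is an arbitrary partition of $K$, and we still put $E_\Sc=\prod_{B\in\Sc}E_B$.

\begin{Lemma}\label{lm:lagrange}
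For nonempty $K$ and all $z$, we have $\sum_{\Sc\vdash K}z^{|\Sc|-1}E_\Sc=(a_K+z)_{|K|-1}$.
\end{Lemma}

\begin{proof}
Let $Y$ be the power series in $t_1,\dots,t_n$ that solves $Y=1+\sum t_iY^{a_i}$. By Lagrange inversion, the coefficient of $\prod_{i\in K}t_i$ in $Y^z$ is $z\,(a_K+z)_{|K|-1}$. Its coefficient in $\log Y$ is therefore $E_K$. Now expand $Y^z=\exp(z\log Y)$.
\end{proof}

Let $E_K'$ be the derivative of $E_K$ with respect to $a_K$. The coefficient of $z$ in the lemma gives
\begin{equation}\label{eq:split}
\sum_{\{B,J\}\vdash K}E_BE_J=E_K'.
\end{equation}

\subsection{Proof of Theorem~\ref{th:main}}
For a function or a $1$-form $F$, put $\Tc F(a)=\sum_{\Sc\in\Pc(a)}E_\Sc F(a_\Sc)$, where forms are pulled back by $a\mapsto a_\Sc$. If $a_B>0$, put
\[
R_B=\sum_{\Sc\in\Pc(a),\ B\in\Sc}\ \sA(a_\Sc)\prod_{B'\in\Sc\setminus\{B\}}E_{B'} .
\]
We prove \eqref{eq:main} and \eqref{eq:geometric} together by induction on $n$. The second identity in \eqref{eq:geometric} reads $R_{\{i\}}=Q_N(a_i)$.

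For $n=3$ we have $\sA=1$ and $\sH=\tau-\sum\varphi(a_i)$, by Proposition~\ref{prop:density}. Malmst\'en's formula
\[
\log\Gamma(x)=\int_0^\infty\Big(\frac{e^{-xt}-e^{-t}}{1-e^{-t}}+(x-1)e^{-t}\Big)\frac{dt}t
\]
gives $\Zc=-\sum\varphi(a_i)$, as required. Let now $n\geq4$.

\medskip\noindent\emph{Step 1: continuity and one special value.}
For fewer than $n$ points, the induction hypothesis shows that $\sA$ is bounded. It also shows that $\sH$ is $O(1+|\log\min a_i|)$, because $\Zc$ is. As $E_B=O(a_B)$ for $|B|\geq2$, the term of a partition tends to zero when one of its $a_B$ does. With Proposition~\ref{prop:continuous}, this proves that $\Tc\sH$, $\Tc\sX$ and $R_{\{i\}}$ are continuous on $\Ab_n$.

Consider $a^*=(a_1,a_2,a_3,1,\dots,1)$, with $(a_1,a_2,a_3)\in\Ab_3$. In a partition belonging to $\Pc(a^*)$, the indices $1,2,3$ lie in different blocks. Any further block has $a_B=1$, and then the term vanishes by Lemma~\ref{lm:regular}. Vandermonde's identity gives
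\begin{equation}\label{eq:special}
\Tc\sH(a^*)=N!\,\sH(a_1,a_2,a_3),\qquad\Tc\sX(a^*)=N!,\qquad R_{\{1\}}(a^*)=Q_N(a_1).
\end{equation}
Since $\Zc(a^*)=\Zc(a_1,a_2,a_3)$, formula \eqref{eq:main} holds at $a^*$.

\medskip\noindent\emph{Step 2: on each chamber, $\Tc(\nabla F)=d(\Tc F)$.}
A term of $\Tc(\nabla F)-\Tc(dF)$ is obtained by merging at least two blocks of a partition into a set $K$ with $a_K>0$. Fix $K$ and the resulting partition $\Sc$. We compute the coefficient of $F(a_\Sc)\prod_{B\in\Sc\setminus\{K\}}E_B\;da_K$.

If two blocks $B,J$ are merged, the contribution is $E_BE_J$, and $a_B,a_J>0$. If more blocks are merged, the definition of $C_I$ singles out one block $B$, and the union $J$ of the others has $a_J<0$. Sum over the partitions of $J$, using the induction hypothesis for $a[J]$. The contribution of $(B,J)$ is
\[
-E_B\,b_J\,Q_{|J|-2}(b_J)=E_BE_J .
\]
Since $a_B+a_J=a_K+1>0$, every splitting $\{B,J\}\vdash K$ occurs exactly once. By \eqref{eq:split} the coefficient is $E_K'$, which proves the claim.

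By Proposition~\ref{prop:ode}, $\Tc\sX$ is constant on each chamber. By Step 1 it equals $N!$ everywhere. This is the first identity in \eqref{eq:geometric}. It shows that $\sA$, and hence each $R_B$, is a polynomial on each chamber.

\medskip\noindent\emph{Step 3: the second identity in \eqref{eq:geometric}.}
In this step the sums are over the sets $B$ with $a_B>0$. Counting blocks gives $\sum E_BR_B=\Tc\sX+2\Tc\sA$. We also have $\Tc(d\sA)=d(\Tc\sA)-\sum R_B\,dE_B$. So Proposition~\ref{prop:ode} and Step 2 yield
\begin{equation}\label{eq:dTH}
d(\Tc\sH)=\sum_B\big(E_B\,dR_B-R_B\,dE_B-E_BR_B\,\varphi'(a_B)\,da_B\big).
\end{equation}
If $|B|\geq2$, then $R_B=Q_{n-|B|-2}(a_B)$ by induction, so the term of $B$ is closed. Applying $d$ gives
\[
\sum_i\varphi'(a_i)\,dR_{\{i\}}\wedge da_i=0 .
\]
On a fixed chamber the $R_{\{i\}}$ are polynomials, and this identity extends to complex $a$. The function $\varphi'$ has a pole at every integer. Hence the polynomial form $dR_{\{i\}}\wedge da_i$ vanishes at the points of infinitely many parallel hyperplanes, and so it is zero. Thus $R_{\{i\}}$ is a polynomial in $a_i$ on each chamber.

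The function $a_i$ is not constant on any wall between two chambers. By continuity the polynomial is therefore the same on all chambers. By \eqref{eq:special} and symmetry it is $Q_N$.

\medskip\noindent\emph{Step 4: integration.}
Put $X_B=\sum_{i\in B}a_i$. For every $B$ in \eqref{eq:dTH} we now have
\[
E_B=\frac{\Gamma(X_B)}{\Gamma(a_B)},\qquad R_B=\frac{\Gamma(s-X_B)}{\Gamma(1-a_B)},\qquad E_BR_B=(-1)^{|B|-1}Q_N(X_B).
\]
So the term of $B$ equals $(-1)^{|B|}Q_N(X_B)\big(\psi(X_B)+\psi(s-X_B)\big)dX_B$. For a nonempty proper subset $B$, exactly one of $a_B$ and $a_{B^c}$ is positive. Moreover $X_{B^c}=s-X_B$ and $Q_N(s-X)=(-1)^NQ_N(X)$. Hence
\begin{equation}\label{eq:dTH2}
d(\Tc\sH)=\sum_B(-1)^{|B|}Q_N(X_B)\,\psi(X_B)\,dX_B,
\end{equation}
where $B$ now runs over all nonempty proper subsets.

We compare this with $d\Zc$. Consider the Barnes zeta function
\begin{equation}\label{eq:barnes}
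\zeta_s(z,X)=\frac1{\Gamma(z)}\int_0^\infty\frac{e^{-Xt}\,t^{z-1}\,dt}{(1-e^{-t})^s}
=\sum_{m\geq0}\frac{Q_N(-m)}{N!\,(X+m)^z}
=\sum_{k=0}^N\frac{(-1)^kQ_N^{(k)}(X)}{N!\,k!}\,\zeta(z-k,X).\end{equation}
Differentiating the definition of $\Zc$ gives
\[
d\Zc=-\lim_{z\to1}\sum_B(-1)^{|B|}\zeta_s(z,X_B)\,dX_B .
\]
As $z\to1$,
\[
N!\,\zeta_s(z,X)=\frac{Q_N(X)}{z-1}-Q_N(X)\psi(X)+P(X)+o(1),
\]
where $P$ is a polynomial of degree at most $N$. The polynomial terms do not contribute. Indeed $dX_B=0$ for the empty set and the full set, and $\sum_{B\subset\{1,\dots,n\}}(-1)^{|B|}f(X_B)=0$ for every polynomial $f$ of degree less than $n$. So \eqref{eq:dTH2} equals $N!\,d\Zc$.

Thus $\Tc\sH-N!\,(\tau+\Zc)$ is constant on each chamber. By Step 1 it is continuous and vanishes at $a^*$, so it is zero. \qed

\subsection{Proof of Theorem~\ref{th:closed} and Corollary~\ref{cor:main}}
For $|K|\geq2$, Lemma~\ref{lm:lagrange} with $z=-a_K$ gives
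\begin{equation}\label{eq:zero}
\sum_{\Sc\vdash K}(-a_K)^{|\Sc|-1}E_\Sc=0 .
\end{equation}
Suppose $a_K>0$. If a block $B$ in this sum has $a_B=0$, then $E_B=0$. If $a_B<0$, use \eqref{eq:zero} for $B$ to replace $E_B$ by
\[
-\sum_{\Sc'\vdash B,\ |\Sc'|\geq2}(-a_B)^{|\Sc'|-1}E_{\Sc'} .
\]
Repeat until all blocks have $a_B>0$. The sets that were split form a nested family. We obtain $\sum_\Sc E_\Sc\,G(a_\Sc)=0$, where $\Sc$ runs over the partitions of $K$ with all $a_B>0$. Here $G(a_\Sc)$ is the sum defining $G_K$, with the blocks of $\Sc$ treated as points.

Apply $\Tc$ to the right hand side of \eqref{eq:closed}, and group the terms according to the coarser of the two partitions. By the identity just proved, only the partition into singletons survives. So the right hand side of \eqref{eq:closed} satisfies the recursion \eqref{eq:main}, whose solution is unique. If all $a_i\leq1$, then $a_B\geq a_K>0$ for $B\subset K$, and only $\Nc=\{K\}$ contributes to $G_K$. This proves Theorem~\ref{th:closed}.

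The identities \eqref{eq:geometric} were proved above, and the second one gives the rest of part (a) of the corollary by induction. For part (b), note that the expression in parentheses in the definition of $\Zc$ vanishes at $t=0$. Hence $\Zc(a)=\zeta_a'(0)$, where
\[
\zeta_a(z)=\frac1{\Gamma(z)}\int_0^\infty\Big(\frac{\prod_i(1-e^{-a_it})}{(1-e^{-t})^{s}}-1\Big)t^{z-1}dt
=\sum_{B\neq\varnothing}(-1)^{|B|}\zeta_s(z,X_B)+\sum_{m\geq1}\binom{m+N}{N}m^{-z}.
\]
Now use \eqref{eq:barnes}, \eqref{eq:closed} and the relation $\zeta'(-k,x+1)=\zeta'(-k,x)+x^k\log x$. \qed

\appendix
\section{Computations in low dimension}\label{sec:examples}

\subsection{Case $n=4$}
Formula \eqref{eq:closed} becomes
\[
\sH_\tau(a)=\tau+\Zc(a)-\sum_{|I|=2,\ b_I>0}b_I\big(\tau+\Zc(a[I])\big).
\]
For quadratic differentials with four simple poles, $a=(\frac12,\frac12,\frac12,\frac12)$. The sum is empty and $\zeta_a(z)=4(4-2^z)\zeta(z-1)$. Hence $\sA=\frac12$ and
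\[
\hA_0/\sA=24\,\zeta'(-1)-1+\tfrac23\log2 .
\]
For the Hodge bundle of the modular curve, the theorem of Bost and K\"uhn \cite{Ku} gives the ratio $24\,\zeta'(-1)-1$. The two agree up to a multiple of $\log2$, as expected for the Legendre family.

\subsection{Case $n=5$}
For $a=(\frac13,\frac13,\frac13,\frac13,\frac53)$, which has an angle larger than $2\pi$, formula \eqref{eq:closed} gives
\[
\sH_\tau(a)=-\tfrac23\,\tau+2\,\Zc(a)-\tfrac83\,\Zc(\tfrac13,\tfrac13,\tfrac13).
\]
Thus $\sA=-\frac29$, which is the value in \cite[Table~2]{Ng}.

The vector $a=(\frac35,\dots,\frac35)$ corresponds to a compact arithmetic ball quotient. Here $\sA=\frac15$ and
\[
\sH_0(a)=2\,\Zc(a)-2\,\Zc(\tfrac15,\tfrac35,\tfrac35,\tfrac35)+\tfrac35\,\Zc(\tfrac15,\tfrac15,\tfrac35).
\]
This is the derivative at $z=0$ of $\sum_{m\geq1}\sum_{k=0}^2c_k(m)(m/5)^{k-z}$, where for $m\equiv1,2,3,4,0\pmod 5$
\[
c_0=(0,1,-1,0,0),\qquad c_1=(2,-3,-3,2,2),\qquad c_2=(10,5,-5,-10,0).
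\]
Let $F=\Q(\sqrt5)$, and let $\chi$ be the quadratic character of $\Q(e^{2\pi i/5})/F$. Decomposing $c_1$ and $c_2$ into Dirichlet characters, we find
\[
\sH_0(a)\equiv\log\frac{\Gamma(2/5)}{\Gamma(3/5)}-\frac15\left(\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\frac{L'(-2,\chi)}{L(-2,\chi)}\right)\pmod{\Q\log5}.
\]
This has the form predicted for Shimura varieties in \cite{MR}.

\end{document}
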